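\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\Hi{\mathcal{H}}
\def\K{\mathcal{K}}
\def\g{\mathfrak{g}}
\def\R{\mathbf{R}}
\def\Ad{\mathrm{Ad}\,}
\def\id{\mathrm{id}}
\def\Aff{\mathrm{Aff}}
\def\a{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\e{\varepsilon}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\Om{\Omega}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{{\bf Two-interval subfactors and Noether's theorem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study internal symmetries of a two-dimensional local conformal net
with discrete spectrum. We assume the split property, strong additivity
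and finite index of the two-interval subfactor, but no rationality of
the chiral parts. We prove Noether's theorem in its strong form: every
one-parameter group of internal symmetries is generated by a unique
conserved current. We also prove that the group of all internal
symmetries is a compact Lie group. As a corollary, this group is finite
if and only if the net has no currents. For nets given by generalized
Longo-Rehren subfactors, we compute its dimension from the modular
invariant matrix.
\end{abstract}

\section{Introduction}

A local conformal net associates a subfactor with any two disjoint
intervals. Kawahigashi, Longo and M\"uger \cite{KLM} identified it,
for a completely rational net, with the Longo-Rehren subfactor
\cite{LR} of the superselection sectors. Kawahigashi \cite{K} extended
this to nets of subfactors. There he found the generalized
Longo-Rehren subfactors of $\a$-induction, by which Rehren \cite{R2}
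had built two-dimensional theories out of chiral ones. These
two-dimensional nets have trivial two-interval subfactors \cite{BKL}.
This property makes sense whether or not the chiral parts are rational,
and it is regarded as the operator algebraic form of modular invariance
\cite{BCKLM}. One would therefore like to derive from it the properties
that a conformal field theory is expected to have.

Noether's theorem is one such property. Doplicher \cite{D},
Doplicher-Longo \cite{DL} and Buchholz-Doplicher-Longo \cite{BDL1}
showed that the split property gives local unitaries implementing a
symmetry in a bounded region. They left open the problem of recovering
a conserved current from these unitaries. Carpi \cite{C} recovered
currents from them in models where the currents are known to exist. In
general a current need not exist \cite{HO}. Benedetti, Casini and
Mag\'an \cite{BCM} traced the known counterexamples to failures of Haag
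duality, and suggested that this is the only obstruction. The chiral
analogue is the question whether all derivations of a rational vertex
operator algebra come from weight one vectors; see Dong-Griess
\cite{DG}.

In this paper we solve the problem for two-dimensional conformal nets
which are split and strongly additive and have finite two-interval
index and discrete spectrum. We prove that the group of all internal
symmetries is a compact Lie group, and that its Lie algebra is the space
of Hermitian fields of weights $(1,0)$ and $(0,1)$. We assume neither
finite generation of the net nor any bound on charges in terms of the
energy. The split property alone gives only compactness of the group
\cite{DL}. So the exclusion of groups such as the $p$-adic integers is
also a part of the result.

The proof uses solitons, that is, automorphisms which are trivial on
the left of an interval and equal to a given symmetry on its right.
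(See M\"uger \cite{M} for their theory in the case of finite groups.)
We construct them from the Longo-Rehren description of the two-interval
subfactor. The argument resembles the index theory of quantum cellular
automata \cite{GNVW}. We then normalize the unitaries which move a
soliton close to the identity, as one normalizes small group elements
in Gleason's approach to Hilbert's fifth problem. A weak limit gives a
current. The main difficulty is that this weak limit could be zero,
with everything escaping to infinite energy. We exclude this by an
identity for four solitons, which is an operator form of crossing
symmetry of twist fields.

Solitons are constructed in Section \ref{S2}, and the main theorem is
proved in Section \ref{S3}. In Section \ref{S4} we return to the
setting of \cite{K}. Our method does not cover higher dimensional
spacetimes.

\section{Two-interval subfactors and solitons}\label{S2}

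Let $\B$ be a local conformal net on the two-dimensional Minkowski space
as in \cite[Section 2]{KL}, acting on a Hilbert space $\Hi$. Thus we
assume isotony, locality, diffeomorphism covariance on both light rays,
positivity of the energy, and a unique cyclic vacuum $\Om$. We write
$\om$ for the vacuum state, $e$ for the projection onto $\Om^\perp$, and
$U$ for the representation of the product of the universal covers of the
two M\"obius groups. A conformal net on $S^1$ is the special case which
depends on only one light ray.

The net extends to the Einstein cylinder. For an interval $I$ of the
time zero circle $S^1=\R\cup\{\infty\}$, let $\B(I)$ be the algebra of
the double cone with base $I$, and let $I'$ be the interior of the
complement of $I$. The $\B(I)$ form a M\"obius covariant net of factors
with $\B(I)'=\B(I')$. The vector $\Om$ is cyclic and separating for
each of them, and the modular groups act geometrically \cite{BGL,KL}.
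We make the following assumptions in Sections \ref{S2} and \ref{S3}.

\begin{itemize}
\item[(A)] The time zero net is split and strongly additive, and the
index $\mu$ of
$\B(I_1)\vee\B(I_3)\subset(\B(I_2)\vee\B(I_4))'$
is finite. Here $I_1,\dots,I_4$ are the consecutive intervals obtained
by removing four points from $S^1$.
\item[(B)] The conformal Hamiltonian $H=L_0+\bar L_0$ has compact
resolvent.
\end{itemize}

Condition (A) is called complete rationality of $\B$ in \cite{KL}. It
does not ask that the chiral parts of $\B$ be rational.

Let $G$ be the group of {\sl internal symmetries}, that is, of unitaries
$g$ which fix $\Om$ and normalize the algebra of every double cone. We
give it the strong operator topology and write $\a_g=\Ad g$. Its
elements commute with all the modular groups, hence with $U$. So $G$ is
compact and metrizable by (B).

We next recall currents. The elements of the local algebras which
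commute with one of the two M\"obius groups form chiral conformal nets
$\A_\pm$. Their vacuum spaces $\Hi_\pm$ consist of all vectors
invariant under that group \cite{R1}. By Henriques-Tener \cite{HT1}, the
finite energy vectors of a conformal net on $S^1$ form a unitary vertex
operator algebra, whose smeared fields are affiliated with the net.

Let $\g$ be the finite dimensional real space of pairs $X=(X_+,X_-)$ of
Hermitian weight one fields of $\A_\pm$. We call its elements
{\sl currents}, and fix a norm on $\g$. Weight one fields satisfy
linear energy bounds, so their real smearings are essentially
self-adjoint and satisfy the Weyl relations \cite{BS}. We regard a real
$f\in C_c^\infty(\R)$ on the time zero line as a function on either
light ray, and put
$$X(f)=X_+(f)+X_-(f),\qquad W_X(f)=e^{iX_+(f)}e^{iX_-(f)}.$$

By the Weyl relations and locality, the restriction of
$\Ad(e^{iX_+(f_+)}e^{iX_-(f_-)})$ to the algebra of a double cone
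$I_+\times I_-$ depends only on the values of $f_\pm$ near $\bar I_\pm$.
Shrinking the supports, we see that it preserves this algebra. Taking
$f_\pm=t$ near $\bar I_\pm$, we obtain a one-parameter group of
automorphisms of the net which commutes with the dilations. It
preserves $\om$, because a local operator $x$ converges weakly to
$\om(x)$ when it is contracted to a point. We denote the corresponding
one-parameter subgroup of $G$ by $\exp(tX)$. Our aim is to show that
the elements $\exp X$ generate an open subgroup of $G$.

We first prepare two estimates. Let $\tau_s$ and $\de_r$ be the
translations and dilations of the time zero line, and $\Aff$ the group
they generate. We put $\|x\|_2=\max(\|x\Om\|,\|x^*\Om\|)$. For a
unitary $u$, we put
$$\si(u)=\|u-\om(u)\|_2=(1-|\om(u)|^2)^{1/2}.$$
Let $\K(I)$ be the closure of $\{x\Om: x=x^*\in\B(I)\}$, and let $h_0>0$
be the lowest eigenvalue of $H$ on $\Om^\perp$.

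\begin{lemma}\label{cluster}
Let $I,J$ be intervals with disjoint closures.
\begin{enumerate}
\item There is $r<1$ such that
$|\langle y^*\Om,Ex\Om\rangle|\le r^h\|x\|_2\|y\|_2$
for $x\in\B(I)$ and $y\in\B(J)$, whenever $E$ is a projection which
commutes with $U$ and $H\ge h$ on its range. If $I=(s-a,s+a)$ and $J$ is
disjoint from $(s-b,s+b)$ with $b>a$, we can take $r=a/b$.
\item If $x_n\in\B(I)$, $\|x_n\|_2$ is bounded and $x_n\Om\to0$ weakly,
then $\om(yx_n)\to0$ uniformly for $y\in\B(J)$ with $\|y\|_2\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By covariance we may assume $I=(-r,r)$ and $J=(-1,1)'$. Let $\Delta$ be
the modular operator of $\B(J')$. We apply the identity of
Buchholz-D'Antoni-Longo \cite[Section 3]{BDL2} to both light rays. It
says that $\Delta^{1/4}U(\de_r)\xi=r^H\Delta^{1/4}\xi$ for $\xi$ in the
domain of $\Delta^{1/4}$. With $x_0=U(\de_r)^*xU(\de_r)\in\B(J')$, we
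get
$$\langle y^*\Om,Ex\Om\rangle
=\langle\Delta^{-1/4}y^*\Om,\,Er^H\Delta^{1/4}x_0\Om\rangle.$$
We have $\|\Delta^{1/4}x_0\Om\|\le\|x\|_2$ and
$\|\Delta^{-1/4}y^*\Om\|\le\|y\|_2$, which gives 1. In 2, the
corresponding vectors $\Delta^{1/4}(x_n)_0\Om$ are bounded and tend to
$0$ weakly, and $r^H$ is compact.
\end{proof}

By continuity, the first estimate holds for vectors in $\K(I)$ and
$\K(J)$ with their Hilbert space norms. The second assertion holds also
for limits along an ultrafilter.

The Bures distance $d(\varphi,\psi)$ of two normal positive functionals
is the infimum of $\|\xi-\eta\|$ over vectors inducing them in a common
normal representation \cite{Bu}. It is a metric, decreases under
restriction, and is invariant under automorphisms. For states it
satisfies $\|\varphi-\psi\|\le2d(\varphi,\psi)$. For any one such pair
$\xi,\eta$, we have by \cite{Al}
\begin{eqnarray}
d(\varphi,\psi)&=&\inf_v\|v\xi-\eta\|,\label{B1}\\
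d(\varphi,\psi)^2&=&\varphi(1)+\psi(1)
-2\inf_x(\varphi(x)\psi(x^{-1}))^{1/2}.\label{B2}
\end{eqnarray}
Here $v$ runs over the unitaries in the commutant, and $x$ over the
positive invertible elements of the algebra.

We write $d_J(\be)$ for the distance between $\om\circ\be$ and $\om$ on
$\B(J)$. For automorphisms of $\B(J)$ we have
$d_J(\be\be')\le d_J(\be)+d_J(\be')$ and $d_J(\be^{-1})=d_J(\be)$. We
also have $d_J(\Ad u)\le2\si(u)$ for any unitary $u$.

\begin{lemma}\label{Bures}
Let $I,J$ be intervals with $\bar I\subset J$.
\begin{enumerate}
\item There is a constant $C$ with $\si(u)\le Cd_J(\Ad u)$ for all
unitaries $u\in\B(I)$.
\item Let $\e_n\to0$, and let $a_n\in\B(I)$ be contractions with
$1-\|a_n\Om\|^2=O(\e_n^2)$. Then the distance between
$\om(a_n^*\,\cdot\,a_n)$ and $\om$ on $\B(J')$ is $o(\e_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. For a unitary $v\in\B(J')$, Lemma \ref{cluster} with $E=e$ gives
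$$|\om(uv)|\le|\om(u)||\om(v)|+r^{h_0}\si(u)\si(v)
\le1-\frac{1-r^{h_0}}2\bigl(\si(u)^2+\si(v)^2\bigr).$$
Thus $\|v\Om-u^*\Om\|^2\ge(1-r^{h_0})\si(u)^2$, and we apply (\ref{B1}).

2. Put $z_n=1-a_n^*a_n$. Then $\|z_n\Om\|^2\le\om(z_n)=O(\e_n^2)$, so
$z_n\to0$ strongly because $\Om$ is separating. The inequality
$|\langle\xi,z_n\Om\rangle|\le\|z_n^{1/2}\xi\|\,\om(z_n)^{1/2}$ then
shows that $\e_n^{-1}z_n\Om\to0$ weakly. By Lemma \ref{cluster}, there
are $\theta_n=o(\e_n)$ with $|\om(z_ny)|\le\theta_n\|y\Om\|$ for all
self-adjoint $y\in\B(J')$.

Let $x\in\B(J')$ be positive and invertible, with distribution $m$ in
the state $\om$. Its distribution for $\om(a_n^*\,\cdot\,a_n)$ is
$(1-k)m$, where $0\le k\le1$ and $\|k\|_{L^2(m)}\le\theta_n$. The
Schwarz inequality gives
$$\bigl(\om(x)\,\om(a_n^*x^{-1}a_n)\bigr)^{1/2}\ge\int\sqrt{1-k}\,dm.$$
By (\ref{B2}), the squared distance is at most
$\sup_x\int(1-\sqrt{1-k})^2dm\le\theta_n^2$.
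\end{proof}

Now let $K,L$ be intervals with disjoint closures. Let $I_1$ be the arc
going from $K$ to $L$ in the positive direction, and $I_3$ the other arc
between them. For $g\in G$, let $S_g(K,L)$ be the set of unitaries $u$
such that $\Ad u$ is $\a_g$ on $\B(I_1)$, is trivial on $\B(I_3)$, and
maps each of $\B(K)$ and $\B(L)$ onto itself. The split property alone
does not give the last condition. By strong additivity, $S_g(K,L)$
increases with $K$ and $L$.

\begin{lemma}\label{factor}
There is a subgroup $G_1\subset G$ of finite index such that $S_g(K,L)$
is non-empty for all $g\in G_1$ and all $K,L$. For any $g\in G$, the
automorphisms $\Ad u|_{\B(K)}$ with $u\in S_g(K,L)$ form at most $\mu$
classes modulo inner automorphisms.
\end{lemma}

\begin{proof}
By \cite{KLM}, the sectors of $\B$ form a fusion category, and each
two-interval subfactor is the Longo-Rehren subfactor of this category.
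(See \cite[Section 2]{KL} for time zero nets.) The group $G$ acts on
the category by $\rho\mapsto\a_g\rho\a_g^{-1}$. A fusion category has
only finitely many tensor autoequivalences up to isomorphism \cite{ENO}.
So the elements whose action is isomorphic to the identity form a
subgroup $G_1$ of finite index. By polar decomposition, these
isomorphisms can be taken unitary. For $g\in G_1$, the automorphism
$\a_g\otimes\id$ then maps the Longo-Rehren $Q$-system to an equivalent
one. Hence it extends to the larger factor of any two-interval
subfactor. (If $\mu=1$, this paragraph is unnecessary and $G_1=G$.)

Choose intervals with $\bar K_0\subset K_1$ and $\bar K_1\subset K$, and
a type I factor $F$ with $\B(K_1)\subset F\subset\B(K)$. Choose
$L_0,L_1,\tilde F$ in the same way for $L$. We write
$\B(K)=N\otimes F$ and $\B(L)=\tilde F\otimes\tilde N$, and put
$$M=\B(K)\vee\B(L)=N\otimes F\otimes\tilde F\otimes\tilde N.$$
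For $g\in G_1$, let $u_0$ be a unitary implementing the above extension
of $\a_g\otimes\id$ to $(\B(K_0)\vee\B(L_0))'$. It exists because this
factor is in standard form.

The automorphism $\theta=\Ad u_0$ preserves $\B(K_0)\vee\B(L_0)$, and
also the algebra of every interval disjoint from $K_0\cup L_0$. By
strong additivity we have $\theta(M)=M$ and
$$\theta(\B(K))\subset N\otimes F\otimes\tilde F,\qquad
\theta(\B(L))\subset F\otimes\tilde F\otimes\tilde N.$$
The factors $\theta(\B(K))$ and $\theta(\B(L))$ are the relative
commutants of each other in $M$. So they contain $N$ and $\tilde N$,
respectively. The splitting theorem of Ge-Kadison \cite{GK} now gives
$\theta(\B(K))=N\otimes R$ and $\theta(\B(L))=\tilde R\otimes\tilde N$
with $R,\tilde R\subset F\otimes\tilde F$.

Since $M$ is the tensor product of $\theta(\B(K))$ and $\theta(\B(L))$,
we have $F\otimes\tilde F=R\vee\tilde R\cong R\otimes\tilde R$. Hence
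$R$ and $\tilde R$ are type I factors. They are infinite dimensional,
since they contain the algebras of intervals in $K_1\setminus K_0$ and
$L_1\setminus L_0$, respectively. So there is a unitary
$v\in F\otimes\tilde F$ with $vRv^*=F$ and $v\tilde Rv^*=\tilde F$, and
then $vu_0\in S_g(K,L)$.

For the second assertion, it is enough to consider $g=1$. An element of
$S_1(K,L)$ is a normalizer for the irreducible subfactor
$M\subset(\B(I_1)\vee\B(I_3))'$ of index $\mu$. There are at most $\mu$
normalizers modulo the unitaries of $M$. If $u\in M$ normalizes
$\B(K)$, then a non-zero slice $(\id\otimes\varphi)(u)$ intertwines the
identity and $\Ad u|_{\B(K)}$. So this automorphism is inner.
\end{proof}

Let $\B_0$ be the union of the $\B(J)$ over the bounded intervals
$J\subset\R$. It acts irreducibly on $\Hi$. Let $K$ be a bounded
interval. We call an automorphism $\be$ of $\B_0$ a {\sl $g$-soliton
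localized in $K$} if, for every bounded $J\supset\bar K$, we have
$\be=\Ad u$ on $\B(J)$ for some $u\in S_g(K,J')$. Thus $\be$ is trivial
on the left of $K$ and is $\a_g$ on the right. By strong additivity, it
is determined by $g$ and its restriction to $\B(K)$. For $a\in\Aff$, we
put $\be^a=\Ad U(a)\circ\be\circ\Ad U(a)^*$. This is a $g$-soliton
localized in $aK$.

From now on we fix $K=(-1,1)$ and $J=(-4,4)$, and put
$$\ell(g)=\inf\{d_J(\be):\be\hbox{ is a $g$-soliton localized in }K\},$$
with $\inf\emptyset=\infty$. Replacing $(K,J)$ with $(aK,aJ)$ does not
change $\ell(g)$.

\begin{proposition}\label{soliton}
\begin{enumerate}
\item For each $g$, there are at most $\mu$ classes of $g$-solitons
modulo inner automorphisms of $\B_0$. For $a\in\Aff$, the solitons
$\be^a$ and $\be$ lie in the same class.
\item We have $g_n\to1$ in $G$ if and only if $\ell(g_n)\to0$.
\end{enumerate}
\end{proposition}

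\begin{proof}
1. Any finitely many solitons are localized in a common interval, so the
bound follows from Lemma \ref{factor}. The group $\Aff$ is generated by
divisible subgroups, so it acts trivially on the finite set of classes.

2. For $x\in\B((-4,-1))$ and $y\in\B((1,4))$, we have
$$|\langle x^*\Om,(g-1)y\Om\rangle|\le2\ell(g)\|x\|\|y\|.$$
So $\ell(g_n)\to0$ implies $g_n\to1$.

For the converse, let $m\ge4$ be an integer. Let $S_m$ be the Polish
group of the pairs $(g,u)$ with $u\in S_g(K,(-m,m)')$, and let
$\Sigma_m$ be its image in $G\times\mathrm{Out}(\B(K))$. The groups
$\Sigma_m$ decrease with $m$. The projection $\Sigma_m\to G$ has a
kernel of order at most $\mu$, and its image contains $G_1$. So the
sequence $\Sigma_m$ is constant from some $m_0$ on. It follows that
for $(g,u)\in S_{m_0}$, the restriction of $\Ad u$ to $\B((-m_0,m_0))$
extends to a $g$-soliton.

The continuous homomorphism $S_{m_0}\to G$ has an image of finite index,
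which is therefore non-meager. Such a homomorphism of Polish groups is
open \cite[Theorem 1.2.6]{BK}. So if $g_n\to1$, there are
$(g_n,u_n)\in S_{m_0}$ for large $n$ with $u_n\to1$. Then
$\ell(g_n)\le2\si(u_n)\to0$.
\end{proof}

Currents give solitons as follows. Fix a smooth function $f_0$ which
goes from $0$ to $1$, with $f_0'$ compactly supported in $K$. For
$X\in\g$, define $\ga_t^X$ on $\B(I)$ to be $\Ad W_X(tf)$, where
$f\in C_c^\infty(\R)$ equals $f_0$ near $\bar I$. This is an
$\exp(tX)$-soliton localized in $K$, and $d_J(\ga_t^X)=O(|t|)$.

\section{Solitons and currents}\label{S3}

We fix a free ultrafilter on the natural numbers. Limits in $n$ and the
symbol $o(\cdot)$ refer to this ultrafilter. Let $\e_n>0$ be a null
sequence, and let $\be_n$ be $g_n$-solitons localized in $K$ with
\begin{equation}\label{small}
d_J(\be_n)=O(\e_n).
\end{equation}
We often drop the index $n$.

By Proposition \ref{soliton}, the automorphisms $\be^a(\be^b)^{-1}$ and
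$(\be^a)^{-1}\be^b$ are inner for $a,b\in\Aff$. The implementing
unitaries are unique up to phase. By strong additivity and Haag
duality, they belong to $\B(I)$ for any bounded interval
$I\supset aK\cup bK$.

\begin{lemma}\label{slide}
These unitaries satisfy $\si=O(\e_n)$, locally uniformly in $a$ and $b$.
\end{lemma}

\begin{proof}
Write $\be^{\de_2}\be^{-1}=\Ad w$ with $w\in\B((-2,2))$. Since
$d_J(\be^{\de_2})\le d_{2J}(\be^{\de_2})=d_J(\be)$, Lemma \ref{Bures}
gives $\si(w)=O(\e_n)$. For an interval $I\supset J$, we have
$$d_{2I}(\be)\le d_{2I}(\be^{\de_2})+2\si(w)=d_I(\be)+2\si(w).$$
By induction, $d_I(\be)=O(\e_n)$ for every bounded $I$. So
$d_I(\be^a)=d_{a^{-1}I}(\be)=O(\e_n)$ locally uniformly in $a$, and we
apply Lemma \ref{Bures} again.
\end{proof}

Let $u=(u_n)$ be a sequence of unitaries in a fixed $\B(I)$, with $I$
bounded and $\si(u_n)=O(\e_n)$. We choose the phases so that
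$\om(u_n)\to1$. Then $u_n$ and $u_n^*$ tend to $1$ strongly. We define
$D(u)$ to be the weak limit of $\e_n^{-1}eu_n\Om$, which does not depend
on this choice of phases. The identity
$eu_nv_n\Om=\om(v_n)eu_n\Om+eu_nev_n\Om$ gives
\begin{equation}\label{additive}
D(uv)=D(u)+D(v).
\end{equation}
In particular, $D(u)$ is the weak limit of
$(2\e_n)^{-1}e(u_n-u_n^*)\Om$, so $D(u)\in i\K(I)$.

Now write $\be^a\be^{-1}=\Ad w(a)$ and put $c(a)=D(w(a))\in\Om^\perp$.
The map $c$ is locally bounded, and (\ref{additive}) gives
\begin{equation}\label{cocycle}
c(ab)=c(a)+U(a)c(b).
\end{equation}

\begin{lemma}\label{decomp}
There are a vector $\eta\in i\K(K)\cap\Om^\perp$ and a continuous real
linear map $j:C_c^\infty(\R)\to\Om^\perp$ such that
$$c(a)=ij(f_0\circ a^{-1}-f_0)+\eta-U(a)\eta.$$
We have $U(a)j(f)=j(f\circ a^{-1})$, and $j(f)\in\K(I)$ if $f$ is
supported in $I$.
\end{lemma}

\begin{proof}
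By (\ref{cocycle}), we have
$(1-U(\tau_t))c(\tau_s)=(1-U(\tau_s))c(\tau_t)$. By Lemma
\ref{cluster}, no non-zero vector in $\Om^\perp$ is invariant under all
$U(\tau_t)$. So the ranges of the operators $1-U(\tau_t)^*$ are total
in $\Om^\perp$. Together with local boundedness, this shows that
$s\mapsto c(\tau_s)$ is weakly continuous.

For a real $\phi\in C_c^\infty(\R)$ and $0<r\le1$, put
$\rho_r(\phi)=\int\phi(s)c(\tau_s\de_r)\,ds$. For $1/2\le q\le1$, the
vectors $\kappa=c(\de_q)$ are bounded and lie in
$i\K(K)\cap\Om^\perp$. We have
$$\rho_{rq}(\phi)-\rho_r(\phi)=\int\phi(s)U(\tau_s\de_r)\kappa\,ds.$$
Lemma \ref{cluster} gives
$|\langle\kappa,U(\tau_s)\kappa\rangle|\le C(1+|s|)^{-h}$, where
$h=\min(h_0,1/2)$. Hence
$$\|\rho_{rq}(\phi)-\rho_r(\phi)\|^2
\le Cr^h\iint|\phi(s)\phi(t)|\,|s-t|^{-h}\,ds\,dt.$$
Summing over dyadic values of $r$, we see that
$\rho(\phi)=\lim_{r\to0}\rho_r(\phi)$ exists in norm and is continuous
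in $\phi$.

If $a\in\Aff$ has slope $k$, then $a\tau_s\de_r=\tau_{a(s)}\de_{kr}$.
So (\ref{cocycle}) gives
$$\rho((f\circ a^{-1})')=c(a)\int f'+U(a)\rho(f')$$
whenever $f'\in C_c^\infty(\R)$. We put $\eta=\rho(f_0')$, and
$j(f)=-i\rho(f')$ for $f\in C_c^\infty(\R)$. The two formulas in the
l. statement follow. For the localization, note that
$c(\tau_s\de_r)\in i\K(K)$ if $\tau_s\de_rK\subset K$. Similarly,
$c(\tau_s\de_r)-c(\tau_t\de_r)\in i\K(I)$ if $\tau_s\de_rK$ and
$\tau_t\de_rK$ are contained in $I$. This suffices because
$\int f'=0$.
\end{proof}

So far we have used only the time zero line. Locality at other times
identifies $j$.

\begin{lemma}\label{current}
There is $X\in\g$ with $j(f)=X(f)\Om$ for all $f$.
\end{lemma}

\begin{proof}
Let $P_0,P$ be the energy and momentum on the Minkowski space.
Translation covariance gives $\hat f_1(P)j(f_2)=\hat f_2(P)j(f_1)$. So
there is a measure $m$ on the closed forward cone such that the spectral
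measure of $j(f)$ is $|\hat f(p)|^2dm(p_0,p)$. It is finite on
$\{|p|\le1\}$, and homogeneous of degree $2$ by dilation covariance.
Hence it vanishes on $\{p=0\}$. In the coordinates $p$ and $v=p_0/p$,
which have the same sign, it has the form $|p|\,dp\,d\nu(v)$ for a
finite measure $\nu$ on $\{|v|\ge1\}$.

Let $k$ be the convolution of $f_1$ with the reflection of $f_2$.
Performing the integration in $p$, we find that
$\mathrm{Im}\langle j(f_1),e^{iP_0}j(f_2)\rangle$ is a non-zero constant
times
$$\int k'(\pm v)\,\mathrm{sgn}(v)\,d\nu(v),$$
with a fixed sign depending on conventions. By locality, this vanishes
when $f_1,f_2$ are supported in intervals at distance greater than $1$.
So $\nu$ has constant density on each of $(1,\infty)$ and
$(-\infty,-1)$. Being finite, it is concentrated on $\{\pm1\}$. A
vector invariant under the translations of one light ray is invariant
under its M\"obius group. Thus $j=j_++j_-$ with $j_\pm(f)\in\Hi_\pm$.
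The projections onto $\Hi_\pm$ commute with the modular operators and
conjugations, so $j_\pm(f)\in\K(I)$ for $f$ supported in $I$.

The space $e\Hi_+$ is a sum of representations with integer lowest
weights. Let $E$ be the projection onto the sum of those with lowest
weight at least $2$. Take $k\in C_c^\infty(K)$ with $\int k=1$. Then
$$j(f)=\lim_{r\to0}\frac1r\int f(s)U(\tau_s\de_r)j(k)\,ds.$$
Let $y$ be localized away from an interval containing the support of
$f$. Lemma \ref{cluster} gives
$\langle y^*\Om,EU(\tau_s\de_r)j(k)\rangle=O(r^2)$ uniformly on this
support. Since $\Om$ is cyclic for such $y$, we get $Ej(f)=0$.

So $j_+$ takes values in a multiple of the lowest weight one
representation. This representation is irreducible for $\Aff$, and is
realized on functions $f$ with the squared norm
$\int_0^\infty p|\hat f(p)|^2dp$. This is proportional to
$\|j_+(f)\|^2$, and $j_+$ intertwines the functions of $P$. By Schur's
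lemma, $j_+(f)=Y(f)\Om+iZ(f)\Om$ for Hermitian weight one fields $Y,Z$
of $\A_+$. Since $\K(I)\cap i\K(I)=0$, we have $Z=0$. The same argument
applies to $j_-$.
\end{proof}

We now come to the main step. It says that if the weak limits vanish,
then the solitons can be replaced with much smaller ones.

\begin{lemma}\label{escape}
If $c(\tau_s)=0$ for all $s$, then $\ell(g_n)=o(\e_n)$.
\end{lemma}

\begin{proof}
In this proof, the index $n$ is dropped and $\be_i$ stands for
$\be^{\tau_{3i}}$, for an integer $i$. It is localized in $K+3i$. Write
$$\be_i\be_j^{-1}=\Ad w_{ij},\qquad \be_i^{-1}\be_j=\Ad\tilde w_{ij},$$
with the phases chosen so that the vacuum expectation values are
non-negative. By assumption, $D(w_{ij})=0$. For $i<j$, we put
$$p(j-i)=\lim\e_n^{-2}\si(w_{ij})^2,\qquad
q(j-i)=\lim\e_n^{-2}\si(\tilde w_{ij})^2.$$
These are finite by Lemma \ref{slide}.

We first show that $p$ is constant. Let $i<j<k<l$. Since $\be_l$ fixes
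$\tilde w_{jk}$, it commutes with $\be_j^{-1}\be_k$. Hence
$$w_{ij}w_{kl}=w_{il}\tilde w_{jk}\quad\hbox{up to a phase.}$$
The two factors on the left are localized in intervals with disjoint
closures. So Lemma \ref{cluster}, applied to
$\e_n^{-1}(w_{ij}-\om(w_{ij}))$, gives
$$\om(w_{ij}w_{kl})=\om(w_{ij})\om(w_{kl})+o(\e_n^2).$$

On the right, we can replace $w_{il}$ with $g_n^*w_{il}$ without
changing any vacuum expectation value. This unitary commutes with the
algebra of the interval $I=(3i+1,3l-1)$, so it belongs to $\B(I')$. The
unitary $\tilde w_{jk}$ is localized in an interval whose closure lies
in $I$. The vectors $\e_n^{-1}eg_n^*w_{il}\Om$ tend to $0$ weakly,
because $g_n\to1$ by Proposition \ref{soliton}. So Lemma \ref{cluster}
also gives
$$\om(w_{il}\tilde w_{jk})=\om(w_{il})\om(\tilde w_{jk})+o(\e_n^2).$$
Comparing the absolute values, we get
$$p(a)+p(a')=p(a+b+a')+q(b)$$
for all positive integers $a,b,a'$. Thus $p(a)+p(a')$ depends only on
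$a+a'$. So $p(a)=p_0+p_1a$, and then $q(b)=p_0-p_1b$. Since $p$ and
$q$ are non-negative, we have $p_1=0$.

Next we regard $\be=\be_0$ as a representation of $\B_0$ on $\Hi$. In
this representation, the vector $\xi_i=w_{i0}^*\Om$ induces the state
$\om\circ\be_i$. The unitary $w_{i0}w_{j0}^*$ is a multiple of $w_{ij}$,
and its vacuum expectation value is $1+O(\e_n^2)$. It follows that
$$\|\xi_i-\xi_j\|^2=2-2\om(w_{ij})+O(\e_n^4)=p_0\e_n^2+o(\e_n^2)$$
for $i\ne j$. That is, the $\xi_i$ are asymptotically the vertices of a
regular simplex.

Fix a positive integer $m$. Let $\tilde K=(1,3m+2)$, and let $\tilde J$
be the concentric interval four times as long. Choose an integer $t$
such that $K+3t$ lies to the right of $\tilde J$. Put
$$\xi=\frac1m\sum_{i=1}^m\xi_i,\qquad
\xi'=\frac1m\sum_{i=t+1}^{t+m}\xi_i.$$
These are the centers of two disjoint faces of the simplex, so
\begin{equation}\label{faces}
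\|\xi-\xi'\|^2=\frac{p_0}m\e_n^2+o(\e_n^2).
\end{equation}

We have $\xi=w_{10}^*x\Om$, where
$x=m^{-1}\sum_{i=1}^mw_{10}w_{i0}^*$. This is a contraction in
$\B((2,3m+1))$ with $\om(x)=1+O(\e_n^2)$. By Lemma \ref{Bures} and
(\ref{B1}), there is a unitary $v\in\B(\tilde K)$ with
$\|v\Om-x\Om\|=o(\e_n)$. Then $\tilde\be=\Ad v^*\circ\be_1$ is a
$g_n$-soliton localized in $\tilde K$. The state $\om\circ\tilde\be$ is
induced by the vector $w_{10}^*v\Om$, which is within $o(\e_n)$ of $\xi$.

Similarly, $\xi'=w_{t+1,0}^*x'\Om$ for a contraction $x'$ which is
localized at a positive distance to the right of $\tilde J$ and
satisfies $\om(x')=1+O(\e_n^2)$. The soliton $\be_{t+1}$ is trivial on
$\B(\tilde J)$. So $\xi'$ induces the functional
$\om(x'^*\,\cdot\,x')$ there, which is within $o(\e_n)$ of $\om$ by Lemma
\ref{Bures}. Together with (\ref{faces}), this gives
$$\ell(g_n)\le d_{\tilde J}(\tilde\be)\le\sqrt{p_0/m}\;\e_n+o(\e_n).$$
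Since $m$ is arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{halve}
There are $\e_0,C>0$ such that for every $g\in G$ with $\ell(g)\le\e_0$,
there is $X\in\g$ with
$$\|X\|\le C\ell(g),\qquad\ell(\exp(-X)g)\le\ell(g)/2.$$
\end{proposition}

\begin{proof}
Suppose not. Then there are $g_n$ with $0<\e_n=\ell(g_n)\le1/n$ such
that the second inequality fails for all $X$ with $\|X\|\le n\e_n$.
Choose $g_n$-solitons $\be_n$ localized in $K$ with
$d_J(\be_n)\le2\e_n$. Let $\eta$ and $X$ be as in Lemmas \ref{decomp}
and \ref{current}. Choose self-adjoint $x_n\in\B(K)$ with
$ix_n\Om\to\eta$ and $\e_n\|x_n\|^2\to0$. Then $v_n=e^{i\e_nx_n}$
satisfies $\si(v_n)=O(\e_n)$ and $D(v)=\eta$. We put
$$\be'_n=\Ad v_n\circ\ga^X_{-\e_n}\circ\be_n.$$
This is an $\exp(-\e_nX)g_n$-soliton localized in $K$, and it satisfies
(\ref{small}).

For $a\in\Aff$, the automorphism $\be'^a\be'^{-1}$ is implemented by
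$$U(a)vU(a)^*\cdot(\ga^X_{-\e})^a(w(a))\cdot
W_X(-\e(f_0\circ a^{-1}-f_0))\cdot v^*.$$
The second factor is the conjugate of $w(a)$ by $W_X(-\e f)$ for a fixed
$f$. So by (\ref{additive}), the value of $D$ on this product is
$$U(a)\eta+c(a)-iX(f_0\circ a^{-1}-f_0)\Om-\eta=0.$$
Lemma \ref{escape} applied to $\be_n'$ gives
$\ell(\exp(-\e_nX)g_n)=o(\e_n)$, which is a contradiction.
\end{proof}

Write $\exp(tX)=e^{itQ_X}$. We regard the {\sl charge} $Q_X$ as an
operator on the algebraic sum of the eigenspaces of $H$.

\begin{lemma}\label{Lie}
The map $X\mapsto iQ_X$ is linear and injective, and its range is a Lie
algebra.
\end{lemma}

\begin{proof}
Let $x\in\B((-2,-1))$, and let $y\in\B((1,2))$ lie in a finite
dimensional $G$-invariant subspace. Take $f$ which is $0$ near
$[-2,-1]$ and $1$ near $[1,2]$. Differentiating
$\om(x\a_{\exp(tX)}(y))=\om(W_X(tf)xyW_X(tf)^*)$, we get
$$\langle x^*\Om,Q_Xy\Om\rangle
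=\langle X(f)\Om,xy\Om\rangle-\langle(xy)^*\Om,X(f)\Om\rangle.$$
The right hand side is linear in $X$. The vectors $x^*\Om$ are dense,
and so are the vectors $y\Om$ by the Peter-Weyl theorem. This proves
linearity. The group $G$ acts linearly on $\g$, and we have
$gQ_Xg^*=Q_{gX}$. Differentiating this along $g=\exp(tY)$, we see that
the range is closed under commutators.

Suppose $Q_X=0$. Then $t\mapsto\ga^X_t$ induces a homomorphism from $\R$
to the finite group of classes of $1$-solitons. It is trivial, so
$\ga_t^X=\Ad v_t$ for unitaries $v_t\in\B(K)$. Take $f$ which is $1$
near $\bar K$. The Weyl relations give
$\ga_t^X(e^{isX_+(f)})=e^{ikst}e^{isX_+(f)}$, with $k\ne0$ unless
$X_+=0$. This means that $\a_{\exp(sX_+)}(v_t)=e^{-ikst}v_t$. Thus
$-kt$ is an eigenvalue of $Q_{X_+}$ for every real $t$. Since $\Hi$ is
separable, we get $X_+=0$, and in the same way $X_-=0$.
\end{proof}

We identify $\g$ with this Lie algebra, and let $\tilde G$ be the
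corresponding simply connected Lie group. Integrating the
representation of $\g$ on each eigenspace of $H$, we get a continuous
homomorphism $\pi:\tilde G\to G$ which is compatible with the exponential
maps. Its kernel is discrete by Lemma \ref{Lie}.

Let $\ell(g)\le\e_0$. Applying Proposition \ref{halve} repeatedly, we
write
$$g=\exp X_1\cdots\exp X_k\cdot g_k,\qquad
\|X_k\|\le2^{1-k}C\e_0,\quad\ell(g_k)\le2^{-k}\e_0.$$
We have $g_k\to1$ by Proposition \ref{soliton}. The corresponding
products of exponentials converge in $\tilde G$, since $\tilde G$ is
complete for a left invariant Riemannian metric. Hence
$g\in\pi(\tilde G)$. By Proposition \ref{soliton} again,
$\pi(\tilde G)$ contains a neighborhood of $1$. So $\pi$ is an open map,
and hence a local isomorphism. This gives our main result.

\begin{theorem}\label{main}
Let $\B$ be a local conformal net on the two-dimensional Minkowski space
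satisfying (A) and (B). Then the group $G$ of all its internal
symmetries is a compact Lie group, and $X\mapsto iQ_X$ is an isomorphism
from the space of its currents onto the Lie algebra of $G$.

In particular, for every continuous one-parameter group $g_t$ of
internal symmetries, there is a unique current $X$ such that
$$\a_{g_t}(x)=e^{itX(f)}xe^{-itX(f)},\qquad x\in\B(I),$$
for every bounded interval $I$ and every real $f\in C_c^\infty(\R)$ which
is $1$ near $\bar I$.
\end{theorem}

A closed subgroup of a Lie group is a Lie group, so we also have the
following.

\begin{corollary}
Under the same assumptions, $G$ is finite if and only if $\B$ has no
non-zero current. No infinite profinite group acts continuously and
faithfully on $\B$ by internal symmetries.
\end{corollary}

\begin{remark}{\rm
Finiteness of $\mu$ cannot be omitted. The tensor square of the
$U(1)$-current net is split and strongly additive and satisfies (B). It
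has an $O(2)$ symmetry, but all its currents have zero charge. Nor is
$\mu=1$ sufficient by itself. The infinite tensor power of the $E_8$
net is strongly additive with $\mu=1$, and its symmetry group contains an
infinite product of copies of $E_8$.
}\end{remark}

\section{Generalized Longo-Rehren nets}\label{S4}

Let $\A$ be a completely rational conformal net on $S^1$. The
eigenspaces of $L_0$ in its vacuum sector are finite dimensional by
\cite[Theorem B]{HT2}. So Theorem \ref{main} applies to $\A$ with no
further assumption.

Suppose now that the eigenspaces of $L_0$ are finite dimensional in every
irreducible sector $\la$ of $\A$. Let $n_\la$ be the dimension of
$\ker(L_0-1)$ in its Hilbert space $\Hi_\la$. As in \cite{K}, let
$N=\A(I)\subset M$ be an irreducible subfactor of finite index whose dual
canonical endomorphism is a sum of sectors of $\A$. Let
$$Z_{\la\la'}=\dim\mathrm{Hom}(\a^+_\la,\a^-_{\la'})$$
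be the modular invariant matrix of its $\a$-induction. The generalized
Longo-Rehren subfactor defines a two-dimensional local conformal net
$\B$ on the space
$\bigoplus_{\la,\la'}Z_{\la\la'}\,\Hi_\la\otimes\bar\Hi_{\la'}$
\cite{R2}. This net satisfies (A) with $\mu=1$ \cite{BKL}, and it
clearly satisfies (B).

Only the vacuum sector $0$ contains a vector of weight zero. So the
vectors of weights $(1,0)$ and $(0,1)$ lie in the summands with $\la'=0$
and $\la=0$, respectively. Theorem \ref{main} thus gives the following.

\begin{corollary}
The internal symmetries of the generalized Longo-Rehren net $\B$ form a
compact Lie group of dimension
$$\sum_\la(Z_{\la0}+Z_{0\la})\,n_\la.$$
\end{corollary}

This counts all internal symmetries of $\B$, including those which do
not preserve the two copies of $\A$.

\end{document}
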